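# $(\log t)^{2/3}$ and $\log t$ superdiffusivity for the 2d stochastic Burgers equation without an explicit invariant measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large time asymptotics of the diffusion coefficient $D(t)$ of the two-dimensional stochastic Burgers equation, driven by smooth conservative noise of strength $T_1$ along the drive and $T_2$ across it. The coupling is small but fixed, the initial condition is flat, and no invariant measure is known explicitly. Outside a narrow window around $T_1=3T_2$ we prove the following. If $T_1<3T_2$, then $D(t)$ obeys the $(\log t)^{2/3}$ law of van Beijeren, Kutner and Spohn, with an explicit constant, and the fluctuation-dissipation relation is restored at large scales. If $T_1>3T_2$, that law fails and $D(t)$ is asymptotic to a multiple of $\log t$. In both regimes the rescaled field has a Gaussian limit. The proof makes the renormalisation group flow of Janssen and Schmittmann rigorous.

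## 1. Introduction

This paper concerns a conserved density $u$ on $\mathbb R^2\ni z=(x,y)$ which is driven in the $x$ direction:
$$\partial_tu=\Delta u+\lambda\,\partial_x(u^2)+\sqrt{2T_1}\,\partial_x\xi_1+\sqrt{2T_2}\,\partial_y\xi_2 .\tag{1.1}$$
This is the standard continuum model of a driven diffusive system [4, 14]. Away from equilibrium, nothing forces the two temperatures to agree. We mollify the white noises $\xi_i$ in space and leave the nonlinearity untouched. No invariant measure is then known explicitly, even if $T_1=T_2$. We show that (1.1) contains *two* superdiffusive universality classes, and we find the sharp asymptotics of $D(t)$ in each.

Divergent transport coefficients in two dimensions have been expected since the work of Alder and Wainwright [1]. For driven diffusive systems, van Beijeren, Kutner and Spohn [4] predicted
$$D(t)\approx(\log t)^{2/3}.\tag{1.2}$$
Yau [22] proved (1.2) for the exclusion process, up to lower order factors and in the sense of Laplace transforms. Refinements of his resolvent method gave the $\sqrt{\log t}$ law for a Brownian particle in the curl of the Gaussian free field [7] and for an anisotropic KPZ equation [6], and gave (1.2) for a Burgers equation [11]. Sharp asymptotics and scaling limits are now known for the Brownian particle [2] (see also [10]), for Burgers equations regularised so as to preserve white noise [8, 9], and for the exclusion process [16].

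All of these results start from an explicit invariant measure: a product measure, a Gaussian measure, or Lebesgue measure for an incompressible flow. A generic system out of equilibrium has none. It was therefore open whether the logarithmic laws are universal, or depend on this special structure. To our knowledge, Theorem 2.2 is the first such law proved without it. It shows that (1.2) holds, with a universal constant, for an open set of parameters, and fails on another open set.

The mechanism is the one-loop flow of Janssen and Schmittmann [14], reviewed in [19]. In that flow the ratio of the effective temperatures has a stable fixed point at $1$ and an unstable one at $3$. The growth $\log t$ beyond the unstable point follows formally from their equations and, when $T_2=0$, from those of Wolf [21]. Our contribution is to prove that the true dynamics follows this flow on all scales.

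The proof is an induction on scales, in the spirit of [2, 5, 18], for the nonlinear solution map of the height function. This map is monotone, convex and Galilean invariant, and it acts on functions of $y$ exactly as the heat semigroup. These properties replace the invariant measure. They turn weak information on typical regions into bounds that hold with overwhelming probability. Second order perturbation theory then gives the flow, with summable errors.

### Organization of the article

Section 2 states the results. Section 3 introduces the height function and the running parameters. Section 4 proves the recursion for these parameters, and Section 5 deduces the main theorems. The appendix contains the a priori bounds and the treatment of the first scales.

## 2. The model and main result

**Assumption 2.1.** The function $U\in C_c^\infty(\mathbb R^2)$ is radial with $\int U=1$. The noises $\xi_1,\xi_2$ are independent space-time white noises convolved in space with $U$.

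Replacing $u$ by $\lambda u$ replaces $T_i$ by $\lambda^2T_i$, so we take $\lambda=1$. We allow $T_1,T_2\ge0$ and put $T=T_1+T_2>0$. The initial condition is $u(0)=0$.

If the initial condition is changed to $s\varphi$, then $\partial_s\mathbb E\,u(t)|_{s=0}=\mu_t*\varphi$ for a probability measure $\mu_t$ (see Lemma 3.1). This is the averaged law of a second class particle. We define
$$D(t)=\frac1{2t}\int x^2\,\mu_t(dz).$$
When white noise is invariant, the same response kernel is the normalised two-point function, and $D$ is the usual bulk diffusivity.

### 2.1. Main result

**Theorem 2.2.** *There are $T_*,c>0$, depending only on $U$, such that for $T\le T_*$ one of the following holds as $t\to\infty$:*
$$\text{(i) } D(t)\sim\Big(\frac{3T_2}{8\pi}\log t\Big)^{2/3},\qquad \text{(ii) } D(t)\sim\Big(\frac{9T_2}{16\pi}\log t\Big)^{2/3},\qquad \text{(iii) } D(t)\sim C_*\log t,$$
*with $0<C_*<\infty$. Case (i) holds if $T_1\le(3-T^c)T_2$. Case (iii) holds if $T_1\ge(3+T^c)T_2$, and then*
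$$C_*=\frac{(T_1-3T_2)^3}{16\pi\,(T_1-T_2)^2}\,\big(1+O(T^c)\big).$$

**Theorem 2.3.** *Let $T\le T_*$, and let $\tau\to\infty$ along powers of two. Then*
$$\sqrt{\tau\log\tau/D(\tau)}\;u\big(\tau t,\sqrt{\tau D(\tau)}\,x,\sqrt\tau\,y\big)$$
*converges in law, jointly for finitely many test functions in $C_c^\infty$ and dyadic rational times, to the solution of*
$$\partial_tv=\Delta v+\sqrt{2s_1}\,\partial_xW_1+\sqrt{2s_2}\,\partial_yW_2,\qquad v(0)=0.\tag{2.1}$$
*Here $W_1,W_2$ are independent space-time white noises. The pair $(s_1,s_2)$ equals $(\frac{8\pi}3,\frac{8\pi}3)$, $(\frac{16\pi}3,\frac{16\pi}9)$ and $(16\pi,0)$ in cases (i), (ii) and (iii) respectively.*

**Remark 2.4.** In case (i) the constant depends on neither $T_1$ nor $U$, and it agrees with that of [9] at temperature $T_2$. Since $s_1=s_2$, the limit preserves white noise. We need $T$ to be small, but it does not tend to zero with the scale. We expect (ii) to occur exactly on a curve, and do not prove this.

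## 3. Preliminaries

We write $u=\partial_xh$, where
$$\partial_th=\Delta h+(\partial_xh)^2+\sqrt{2T_1}\,\xi_1+\sqrt{2T_2}\int_0^x\partial_y\xi_2\,dx'.\tag{3.1}$$
Let $S_{s,t}f$ be the solution at time $t$ with datum $f$ at time $s$. Data are continuous and grow at most linearly. Let $L_{s,t}$ solve (3.1) without the nonlinear term and with zero datum, and let $G_{s,t}$ be the part of $L_{s,t}$ driven by $\xi_2$.

The field $\partial_xL$ is smooth in space and grows at most logarithmically. Hence $S_{s,t}f-L_{s,t}$ solves a classical Hamilton–Jacobi–Bellman equation, whose solution is the value function [13]:
$$S_{s,t}f(z)=L_{s,t}(z)+\sup_\alpha E\Big[f(Z_s)+\int_s^t\big(2\alpha_r\,\partial_xL_{s,r}(Z_r)-\alpha_r^2\big)dr\Big].\tag{3.2}$$
Here $Z=(X,Y)$ runs backwards from $Z_t=z$ with generator $\Delta+2\alpha\partial_x$. The optimal control is $\alpha=\partial_xh$. We call the optimal process the *particle* of $h$, and write $Q^h$ for its law and expectation.

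**Lemma 3.1.** *Let $h,h'$ be solutions on $[s,t]$ with the same noise, and let $v=h'-h$.*

*(a) Under $Q^h$, $Y$ is a Brownian motion with generator $\partial_y^2$. If $\varphi=\varphi(y)$, then $S_{s,t}(f+\varphi)=S_{s,t}f+e^{(t-s)\partial_y^2}\varphi$.*

*(b) $Q^h[v_s(Z_s)]\le v_t(z)\le Q^{h'}[v_s(Z_s)]$. The gap between these bounds dominates the relative entropy of $Q^{h'}$ with respect to $Q^h$.*

*(c) The map $f\mapsto S_{s,t}(h_s+f)-h_t$ is analytic on $C_b(\mathbb R^2)$. Its derivative at $0$ is $f\mapsto Q^h[f(Z_s)]$, and its $j$-th derivative is bounded by a constant depending only on $j$.*

*(d) Modulo functions of $(t,y)$, the law of the dynamics is invariant under translations, under the reflections of $x$ and of $y$, and under $h\mapsto \vartheta x+\vartheta^2t+h(t,x+2\vartheta t,y)$.*

*Proof.* Parts (a) and (d) are read off the equation; the last symmetry uses that the noise is white in time. With $\mathcal L^h=\Delta+2\partial_xh\,\partial_x$ we have
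$$\partial_tv=\mathcal L^hv+(\partial_xv)^2=\mathcal L^{h'}v-(\partial_xv)^2 .$$
Itô's formula gives (b), because the relative entropy equals $Q^{h'}\int(\partial_xv)^2$.

For (c) we use the fixed point argument of [20]. Suppose $\partial_tv=\mathcal L^hv+q$. Itô's formula for $v$ and $v^2$ gives
$$\|v\|_\infty+\sup\Big(Q^h\!\!\int|\nabla v|^2\Big)^{1/2}\le C\Big(\|v_s\|_\infty+\sup Q^h\!\!\int|q|\Big),$$
with suprema over starting points and times. In the norm on the left, Picard iteration with $q=(\partial_xv)^2$ converges for $\|f\|_\infty$ below a universal constant. $\square$

Let $H_{s,t}=S_{s,t}0$. The field $\mathring H=H-G-\mathbb EH$ is centred and stationary in space. By (c) and (d), $\mu_t$ is the averaged law of the displacement of the particle of $H_{0,\cdot}$ over $[0,t]$.

A *scale* is a number $\tau\in\{1,2,4,\dots\}$. For $n\in\mathbb Z$ we define
$$\Psi_n[g]=S_{n\tau,(n+1)\tau}\big(H_{(n-1)\tau,n\tau}+g\big)-H_{n\tau,(n+1)\tau}.$$
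For any solution $h$, the functions $g_n=h(n\tau)-H_{(n-1)\tau,n\tau}$ satisfy $g_{n+1}=\Psi_n[g_n]$. The subtraction removes the roughness of $h$ below the scale $\tau$. The maps $\Psi_n$ are monotone and convex, and they form a stationary $1$-dependent sequence. We write $\Pi_n^g(z,\cdot)$ for the Markov kernel $D\Psi_n[g]$. We decompose
$$\Psi_n[0]=\mathfrak c+\gamma_n+\omega_n,\qquad \gamma_n=e^{\tau\Delta}G_{(n-1)\tau,n\tau}.$$
Here $\mathfrak c$ is a constant and $\omega_n$ is a difference of two fields $\mathring H$. Moreover $\partial_x\gamma_n=\partial_y\omega_n'$, where $\omega'_n$ is the stationary Gaussian field obtained by smoothing $\sqrt{2T_2}\,\xi_2$ in the same way.

The running diffusivity and noise strength are
$$\nu(\tau)=\frac1{2\tau}\mathbb E\int x^2\,\Pi^0_0(0,dz),\qquad \Gamma(\tau)=\frac1{2\tau}\sum_{|n|\le1}\int\mathbb E[\omega_0(0)\omega_n(z)]\,dz .$$
The last integral converges by Lemma 4.3, and $\Gamma\ge0$ as a limit of variances. We put
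$$\varepsilon^2=\frac{\Gamma+\nu T_2}{\nu^{5/2}},\qquad a=\frac{\Gamma}{\Gamma+\nu T_2},\qquad \Lambda=\frac1T+\log\tau .$$

In the *units of scale $\tau$* we divide $t,x,y,h$ by $\tau,\sqrt{\nu\tau},\sqrt\tau,\varepsilon\nu$ respectively. The coefficient of $(\partial_xh)^2$ then becomes $\varepsilon$. The variances of $\omega$ and $\omega'$ per unit space-time volume become $2a$ and $2(1-a)$, and their integrated covariance vanishes by reflection in $y$. We write $P=e^{\Delta}$ in these units.

## 4. The renormalisation flow and the diffusivity

### 4.1. Recursive estimates

**Theorem 4.1.** *There are $T_*,\eta_0>0$ and $\kappa\in(0,\frac12)$ such that the following holds for $T\le T_*$. If $\tau\le\Lambda^{\eta_0}$, then $|\nu-1|+|\Gamma-T_1|/T\le\Lambda^{-3/4}$. If $2\tau>\Lambda^{\eta_0}$, then*
$$\begin{aligned}\frac{\nu(2\tau)-\nu}{\nu}&=\varepsilon^2\log2\;\frac{3-2a}{16\pi}+O(\Lambda^{-1-\kappa}),\\ \frac{\Gamma(2\tau)-\Gamma}{\Gamma+\nu T_2}&=\varepsilon^2\log 2\;\frac{3-4a+4a^2}{32\pi}+O(\Lambda^{-1-\kappa}),\end{aligned}\tag{4.1}$$
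*where parameters without an argument are evaluated at $\tau$.*

We first state the induction hypothesis. Let $b=1/100$, $\varrho=\Lambda^{5b}$ and $\theta=\varrho\Lambda^{b/100}$. Let $\|\cdot\|$ be the $C^\beta$ norm, where $\beta\in(0,\frac14]$ is the absolute constant of Lemma 4.6. With $\ell(z)=\log(3+|z|)$, let $\|F\|_*$ be the least constant such that
$$|F(x',y)-F(x,y)|+|\partial_yF(x',y)-\partial_yF(x,y)|\le\|F\|_*\,\ell(z)\max\big(|x'-x|^{1/3},|x'-x|^{2/3}\big).$$
In the units of scale $\tau$, set
$$\mathcal E=\sup_{\|F\|_*\le\theta}\ \sup_{|z|\le2}\big|\Psi_0[F]-PF-\mathfrak c-\gamma_0\big|.$$
We write $\mathcal E_n(z)$ for its translates. Hypothesis $\mathbf H(\tau)$ consists of three statements.

- **(H1)** $\Lambda/100\le\varepsilon^{-2}\le2\Lambda$ and $\frac12\le\nu\le\Lambda$. If $\tau\ge2$, the ratios $\nu(\tau)/\nu(\tau/2)$ and $\varepsilon(\tau)/\varepsilon(\tau/2)$ are within $\Lambda^{-2/3}$ of $1$.
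- **(H2)** $\|\mathcal E\|_{L^{p_0}}\le\Lambda^b$, where $p_0$ is a constant fixed in Lemma 4.4.
- **(H3)** With probability at least $1-1/\Lambda$, the following hold for $|z|,|z'|\le2$. If $\|g\|_\infty\le\varrho$ and $|z-z'|\le\frac1{10}$, then $d_{TV}(\Pi^g(z),\Pi^g(z'))\le\frac12$. If $\|g\|\le\varrho$ and $\|f\|\le1$, then $|D^2\Psi[g](f,f)(z)|\le\Lambda^{-1/4}$.

Lemma A.1 starts the induction. **For the rest of this section we assume $\mathbf H(\tau)$ for all $\tau\le\tau_*$.** We freeze $\Lambda,\nu,\Gamma,\varepsilon,a$ at $\tau_*$. All estimates concern scales $\tau\in[\tau_*\Lambda^{-K},2\tau_*]$, with $K$ arbitrary but fixed. By (H1), the frozen units at such $\tau\le\tau_*$ differ from the true ones by factors $1+o(\Lambda^{-1/2})$. Each use of $\mathbf H$ below leaves room for this.

Following [12], we write $A\prec B$ if $\mathbb P(|A|>\Lambda^\eta B)\le\Lambda^{-D}$ for all $\eta,D>0$ and all $\Lambda\ge\Lambda_0(\eta,D)$. This is required uniformly in $T_1,T_2,\tau_*$ and $\tau$. For fields, the bound is uniform on balls whose radius is any fixed power of $\Lambda$. A quantity is *negligible* if it is $\prec\Lambda^{-D}$ for every $D$.

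We compare the scales $\tau$ and $N\tau$, where $N\asymp\Lambda^\eta$ is a power of two and $\eta>0$ is as small as we like. Exponents $c,C$ do not depend on $\eta$. Objects at scale $N\tau$ carry a tilde. By definition,
$$\tilde\Psi[g]=g_{2N}-g'_{2N}.\tag{4.2}$$
Here $g_1=0$, $g'_{N+1}=0$, both sequences evolve by the maps $\Psi_n$, and $g$ is added to $g_N$. The Gaussian parts satisfy $\|\gamma_n\|_*\prec1$ and
$$\sum_{n=1}^NP^{2N-1-n}\gamma_n-\tilde\gamma=\sum_{n=1}^Nq_n*\omega_n',\qquad |q_n(z)|\le CN^{-1}e^{-c|z|^2/N}.\tag{4.3}$$
Indeed, $q_n$ is $\partial_x^{-1}\partial_y$ of the difference of two heat kernels with the same $y$-marginal. The field (4.3) is $\prec1$, also in the local $C^\beta$ norm at scale $N\tau$.

We will repeatedly use the following *bootstrap*. Suppose that a scale-dependent quantity $A$ satisfies $A\prec\Lambda^C$, that $A\prec\tau^CB$ for $\tau\le\Lambda^{\eta_0}$, and that
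$$A\prec\Theta\quad\Longrightarrow\quad\tilde A\prec N^{-c}\Theta+N^CB .\tag{4.4}$$
Here $B\ge\Lambda^{-C}$. A bounded number of iterations gives $A\prec N^CB$, and hence $A\prec B$ because $\eta$ is arbitrary. The bound for $\tau\le\Lambda^{\eta_0}$ always comes from Lemma A.1.

### 4.2. Generalities about the maps

Call $g$ *tame* if, for some fixed $K$,
$$|g(x',y)-g(x,y)|\le(\Lambda\ell(z))^K(1+|x'-x|)^{2/3}.$$
The *particles of $\Psi[g]$* are those of the two solutions in its definition. They may start at any time, and they run back to the flat initial condition. The next result is proved in the appendix.

**Proposition 4.2.** *For every $K$ there is $C$ such that, with probability at least $1-e^{-\Lambda}$, for all $z$ and $v>0$,*
$$|\mathring H_{s,t}(z)|\le(\Lambda\ell(z))^C,\qquad Q\big(\sup|Z-z|>v(\Lambda\ell(z))^C\big)\le2e^{-v^{3/4}}.$$
*The first bound holds for all $|s|,|t|\le8\tau_*$ with $s$ an integer, in the original units. The second holds in the units of scale $\tau$, for all particles of $\Psi_0[g]$ with $g$ tame of exponent $K$. The statement remains true if $\Lambda$ is replaced by a larger number.*

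In particular, the $g_n$ in (4.2) are tame if $g$ is. By the last sentence and Lemma 3.1(c), the quantities below have moments bounded by powers of $\Lambda$. Bounds of type $\prec$ therefore pass to expectations.

**Lemma 4.3.** *Let $g$ be tame and $R\ge\Lambda^\eta$. Resampling the noise outside the strip $|y|\le3R$ changes $\Psi_0[g]$, $\gamma_0$ and $\mathring H_{0,1}$ on $\{|z|\le2\}$ by negligible amounts. The same holds for the square $[-3R,3R]^2$, provided the particles leave the ball of radius $R$ with negligible probability.*

*Proof.* The old and new solutions solve the same equation in the strip, or square, of half-width $2R$. Apply Lemma 3.1(b) with the particle stopped at its boundary. There, the two fields $G$ differ by a Gaussian field whose sources are at distance of order $R$. With Proposition 4.2, the two solutions thus differ on the boundary by at most $\Lambda^C(1+|z|)$. The probability of reaching the boundary is negligible, by Lemma 3.1(a) in the case of the strip. $\square$

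The square version always applies with $R=\Lambda^C$. Increasing $\Lambda$ shows that correlations beyond this distance decay faster than any power.

**Lemma 4.4.** $\mathcal E\prec\Lambda^{2b}$.

*Proof.* Suppose that $g_{n_0}=F+e$ is tame, with $\|F\|_*\prec\theta N^{-1/6}$. For at most $2N$ steps, define $F_{n+1}=PF_n+\mathfrak c+\gamma_n$ and $e_n=g_n-F_n$. Then $\|F_n\|_*\prec\|F\|_*+N$, and
$$e_{n+1}=\Psi_n[F_n+e_n]-\Psi_n[F_n]+r_n,\qquad |r_n|\le\mathcal E_n .$$
Lemma 3.1(a,b) and Proposition 4.2 give, up to a negligible error,
$$|e_n(z)|\le\sup|e|+\sum_{m<n}\big(e^{(n-1-m)\partial_y^2}\,\bar r_m\big)(y),\qquad \bar r_m(y')=\sup_{x'}|r_m(x',y')| .\tag{4.5}$$
The suprema run over distances at most $\Lambda^{C_0}$.

Now take $\|F\|_*\le\theta$ at scale $N\tau$. At scale $\tau$ its seminorm is at most $\theta N^{-1/6}$. So (4.5) applies to both sequences in (4.2), with an absolute $C_0$. Fix $p_0=(C_0+2)/b$.

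Call $(m,j)$ *bad* if $\sup_{x'}\mathcal E_m(x',y)>\Lambda^{2b}$ for some $y\in[j,j+1]$. By (H2), this has probability at most $1/\Lambda$. Only $O(N^2)$ pairs matter. By Lemma 4.3, well separated pairs are independent up to negligible errors. Hence the number of bad pairs is $\prec1$.

Assume $\mathcal E\prec\Theta$. Then $e_n,e_n'\prec N\Lambda^{2b}+\Theta$. A bad pair followed by $M$ steps contributes only $M^{-1/2}\Theta$ to (4.5). For the last $M\asymp N^{1/10}$ steps we follow the differences $d_n=e_n-e_n'$ and $J_n=F_n-F'_n$, which satisfy
$$d_{n+1}=\big(\Psi_n[g_n'+J_n+d_n]-\Psi_n[g_n'+J_n]\big)+\big(\Psi_n[g'_n+J_n]-\Psi_n[g'_n]-PJ_n\big).$$
The first bracket propagates as in (4.5). By convexity, the second is bounded by $N^{-1/7}$ times the same expression with $\pm N^{1/7}J_n$ in place of $J_n$. Since $\|F_n'\pm N^{1/7}J_n\|_*\ll\theta$, it is $\prec N^{-1/7}(N\Lambda^{2b}+\Theta)$. Therefore
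$$d_{2N}\prec N^2\Lambda^{2b}+N^{-1/30}\Theta .$$
By (4.3), $J_{2N}=P^NF+N\mathfrak c+\tilde\gamma+O_\prec(1)$. Taking expectations with $F=0$ bounds $\tilde{\mathfrak c}-N\mathfrak c$. This proves (4.4), and Proposition 4.2 gives $\mathcal E\prec\Lambda^C$. $\square$

Consider a solution started flat at time $0$, and let $n\le\Lambda^K$. Write $n$ in base $N$ and apply (4.5) once for each digit. This gives
$$g_n=F+e,\qquad \|F\|_*+|e|\prec\Lambda^{2b}.\tag{4.6}$$

Call a tame $g$ *admissible* if $g=F+e$ with $\|F\|_*+|e|\prec\varrho$. It may depend on the noise in any way, so statements about admissible $g$ are uniform in $g$. By (4.5), the $g_n$ in (4.2) are admissible if $g$ is.

**Lemma 4.5.** *If $g$ is admissible, the particles of $\Psi[g]$ satisfy $\sup|Z-z|\prec1$. The Wasserstein distance between $\Pi^g(z)$ and $P(z,\cdot)$ is $\prec\Lambda^{-c}$.*

*Proof.* Let $\|f\|_*\le1$ and $s=\sqrt{\theta\varrho}$. By convexity and Lemma 4.4,
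$$\pm\Pi^gf\le s^{-1}\big(\Psi[g\pm sf]-\Psi[g]\big)\le\pm Pf+O_\prec(\Lambda^{-b/200}).\tag{4.7}$$
Take for $f$ a smooth cut-off. It follows that each step of the particle in (4.2) exceeds $\log\Lambda$ with conditional probability at most $\Lambda^{-c}$. So the number of such steps is $\prec1$.

Suppose displacements at scale $\tau$ are $\prec\Theta$. We use this bound for the long steps, for incomplete steps and for the flat initial step. Displacements at scale $N\tau$ are then $\prec N^{1/2}+N^{-1/2}\Theta$, and the bootstrap gives the first claim. The second follows from (4.7) by mollifying and truncating a Lipschitz function. $\square$

We record two consequences. First, suppose two admissible data agree, modulo functions of $y$, on a ball of radius $\Lambda^\eta$. By Lemma 3.1(b), their kernels at the centre are negligibly close in total variation. We may therefore *cut off* data at that distance.

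Second, Lemma 4.3 now applies to squares with $R=\Lambda^\eta$, for every $\eta$. We call fields with this property *local*. Up to negligible errors, a sum of local terms splits into $\prec1$ sums of independent terms.

**Lemma 4.6.** *There is an absolute $\beta\in(0,\frac14]$ such that, for $\|g\|_\infty\le1.4\varrho$ and up to a negligible error,*
$$d_{TV}\big(\Pi^g(z),\Pi^g(z')\big)\prec|z-z'|^{4\beta}.$$
*Outside an event of negligible probability, this distance is at most $\frac12$ for $|z-z'|\le\frac15$.*

*Proof.* *Step 1: the second claim for $\|g\|_\infty\le0.9\varrho$.* We prove it at scale $N\tau$. By (4.6) and Lemma 3.1(b), each $g_n$ is bounded by $0.95\varrho$ on balls of radius $N^{1/4}$, modulo functions of $y$. So (H3) applies to its cut-offs.

Call a step *good* if the event in (H3) holds around all lattice points within distance $N$. Each step is good with probability at least $\frac12$, and steps are $1$-dependent. Outside a negligible event there are good steps in both $[\frac{13}8N,\frac74N]$ and $[\frac54N,\frac{11}8N]$.

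By Lemma 4.5, any block of $m\le N$ steps is within Wasserstein distance $o(1)$ of $P^m$. Also $d_{TV}(P^m(z),P^m(z'))\le|z-z'|/\sqrt{4\pi m}$. We can thus couple the particles so that, with probability $0.8$, they are at distance $o(1)$ when they reach the first good step. There they merge with probability $\frac12$. If they do not, they are at distance $\prec1$, and we bring them together before the second good step with probability $1-o(1)$. They merge with total probability at least $0.8\cdot\frac34-o(1)>\frac12$.

*Step 2: the first claim for $\|g\|_\infty\le0.8\varrho$.* Let $\psi$ solve the linearised equation on $[0,1]$ with $|\psi(0)|\le1$. Let $M$ be a large power of two. Let $m_j$ be the largest oscillation of $\psi(1-M^{-j})$ over distances $\frac15M^{-j/2}$, within a ball of polynomial radius which shrinks slightly with $j$.

The times $1-M^{-j}$ and $1-M^{-j+1}$ are separated by $M-1$ steps at scale $\tau/M^j$. By (4.6), Step 1 applies to them. Couple the particles maximally in the first step. If they have not merged, Lemma 4.5 lets us keep their expected distance bounded by an absolute constant during the other steps. Up to a negligible error,
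$$m_j\le\big(\tfrac12+CM^{-1/2}\big)m_{j-1}\le\tfrac23m_{j-1}$$
for an absolute $M$. Below the scale $\Lambda^{\eta_0}$, including below $1$, the same inequality follows from Lemma A.1. We iterate until $M^{-j/2}\approx|z-z'|\vee\Lambda^{-K}$. The one remaining step moves the particles by $O(M^{-j/2})$ on average. This gives the claim with $4\beta=\log(3/2)/\log\sqrt M$.

*Step 3: enlarging the ball.* Let $\|g\|_\infty\le1.5\varrho$ in (4.2). By Step 2 at scale $N\tau/4$, the effect of $g/2$ on the solution at time $\frac54N$ is Hölder continuous on the length scale $\sqrt N$. Its oscillation on balls of radius $N^{1/4}$ is therefore $o(\varrho)$, and it remains so by Lemma 4.5. The other half of $g$ contributes at most $0.75\varrho$. Hence Step 1 applies to $g$, and Step 2 then applies with radius $1.4\varrho$. $\square$

### 4.3. Sharp bounds

Put $B_1=D\Psi[0]-P$ and $B_j=D^j\Psi[0]/j!$ for $j=2,3$. Let $\rho_1$ be the supremum of $\|D\Psi[g]-P\|$ over $\|g\|\le1.2\varrho$, and let $\rho_j$, $j\ge2$, be that of $\|D^j\Psi[g]\|$. In these operator norms, inputs are measured in $C^\beta$ and outputs in $C^\beta$ on a unit ball. We disregard negligible errors in the supremum norm, which is harmless by Lemma 3.1(c).

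These operators vanish on functions of $y$. They are local, and they see an input $f$ only within distance $\prec1$. Both facts follow from those for $\Psi[g+sf]$ by interpolation in $s$, using Lemma 3.1(c). We write $[f]$ for the local $C^\beta$ seminorm modulo functions of $y$.

Finally, let $\mathfrak m$ be the supremum of $|\mathbb E[V_1V_2V_3]|$ over variables $V_i=\int(\varphi_i\omega_{n_i}+\varphi_i'\omega'_{n_i})$. Here $\varphi_i,\varphi'_i$ are bounded by $1$ and supported in a unit square.

**Proposition 4.7.** *Up to a negligible error, $\mathbb EB_2(x,x)=\varepsilon$. Moreover*
$$\|\omega\|\prec1,\qquad \|B_1\|+\rho_2+\mathfrak m\prec\varepsilon,\qquad \rho_3+\|B_2-\mathbb EB_2\|\prec\varepsilon^2,\qquad\rho_4\prec\varepsilon^3 .$$

*Proof.* Lemma 3.1(d) gives $\mathbb E\Psi[sx]=\mathfrak c+sx+\varepsilon s^2$. Cutting off $x$ and taking $s=\Lambda^{-K}$ proves the first claim.

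*Step 1: rough bounds.* Lemmas 4.5 and 4.6 and interpolation give $\rho_1\prec\delta:=\Lambda^{-c}$. Next consider the function $s\mapsto\Pi^{g+sf}f(z)-\Pi^{g+sf}f(z')$. It is $\prec|z-z'|^{4\beta}$, and its fourth derivative is at most $\Lambda^C$. Interpolation in $s$ gives $\rho_j\prec\Lambda^C$ for $j\le4$.

By (4.2) with $N=2$, we have $\tilde\Psi[0]=\int_0^1\Pi^{sg_3}g_3\,ds$. Lemma 4.6 and (4.6) then give $\|\omega\|\prec\Lambda^{2b}$.

Since $\delta N^C\ll1$, the linearised steps in (4.2) obey the same bounds as the heat semigroup. If $\|g\|\le1.2\varrho$ at scale $N\tau$, then $[g_n]\prec\varrho N^{-\beta/2}$, so the cut-offs of $g_n$ have norm at most $\varrho$.

Let $\|f\|\le1$ at scale $N\tau$. Step $n\in[N,2N)$ comes after $m=n-N$ steps and before $k=2N-1-n$ steps. We have $[P^mf]\lesssim N^{-\beta/2}(1+m)^{-(1-\beta)/2}$, and each further derivative gains $m^{-1/2}$. Applying $P^k$ and passing to the scale $N\tau$ costs a factor $(N/(1+k))^{\beta/2}$. A $j$-linear operator at step $n$ therefore enters with the weight $w_{j,n}=(N/(1+k))^{\beta/2}[P^mf]^j$. These weights satisfy
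$$\max_nw_{2,n}\lesssim N^{-\beta/2},\qquad\sum_nw_{2,n}\lesssim1,\qquad\sum_nw_{j,n}\lesssim N^{-\beta}\quad(j\ge3).\tag{4.8}$$

*Step 2: higher derivatives.* Apply the chain rule to $D^2\tilde\Psi$. Only $\prec1$ steps are not good. For these, and for the last step, we use $\rho_2\prec\Theta$ and the first bound in (4.8). For the other steps we use (H3), and Lemma 4.6 converts the supremum norm into the Hölder norm. The bootstrap gives $\rho_2\prec\Lambda^{-1/4}$.

The chain rule and the last bound in (4.8) give
$$\tilde\rho_3\prec N^{-\beta}\rho_3+N^C\rho_2^2,\qquad\tilde\rho_4\prec N^{-\beta}\rho_4+N^C(\rho_2\rho_3+\rho_2^3).$$
Thus any bound $\rho_2\prec\Theta$ with $\Theta\ge\varepsilon$ implies $\rho_3\prec\Theta^2$ and $\rho_4\prec\Theta^3$.

*Step 3: $\omega$.* Suppose $\|\omega\|\prec\Theta$ with $\Theta\ge1$. Then
$$\tilde\omega=\sum_{n=1}^N\big(P^{2N-1-n}\omega_n+q_n*\omega_n'\big)+O_\prec(N^C\delta\Theta).\tag{4.9}$$
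Split the terms containing $\omega_n$ into space-time cubes of side $N^{1/4}$. On each cube the heat kernel is constant up to a relative error $\prec N^{-1/4}$. By the definition of $\Gamma$, each cube has variance $\prec N^{-5/4}(1+N^{-1/4}\Theta^2)$. Its size is $\prec N^{-1/4}\Theta$, and $\prec N^{5/4}$ cubes matter. Bernstein's inequality bounds the sum, and its gradient at scale $N\tau$, by $O_\prec(1+N^{-1/8}\Theta)$. Hence $\|\omega\|\prec1$.

*Step 4: $B_2$.* We have
$$\tilde B_2(f,f)=\sum_nP^kB_{2,n}(P^mf,P^mf)+O_\prec\big(N^C(\delta\rho_2+\rho_3)\big).\tag{4.10}$$
Fix a small $c_1>0$. The steps with $\min(m,k)\le N^{1-c_1}$ have total weight $O(N^{-c})$. In the other steps, Taylor expansion replaces $B_{2,n}(P^mf,P^mf)$ by $(\partial_xP^mf)^2B_{2,n}(x,x)$, at a cost $N^{-c}\rho_2$.

The mean of $B_{2,n}(x,x)$ contributes $O(\varepsilon)$. Its centred part defines an integral kernel acting on $f\otimes f$. This kernel is a sum of at most $N$ centred, $1$-dependent terms, each bounded by $N^{Cc_1-1}\rho_2$ times a fixed Gaussian density. The same holds for its gradient at scale $N\tau$. By Hoeffding's inequality it contributes $\prec N^{Cc_1-1/2}\rho_2$.

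Finally $\tilde\rho_2\le2\|\tilde B_2\|+2\varrho\tilde\rho_3$, and $\varrho\Lambda^{-1/4}\le\Lambda^{-1/5}$. The bootstrap gives $\rho_2\prec\varepsilon$, and Step 2 bounds $\rho_3$ and $\rho_4$.

*Step 5: $B_1$.* Suppose $\|B_1\|\prec\Theta$. Then
$$\tilde B_1f=\sum_nP^kB_{1,n}P^mf+O_\prec\big(N^C(\delta\Theta+\varepsilon)\big).$$
The steps with $\min(m,k)\le N^{\beta/4}$ contribute $\prec N^{-\beta/4}\Theta$. In the other steps, expand $P^mf$ to second order. The remainders add up to $O_\prec(N^{-\beta/2}\Theta)$. We are left with sums $\sum_nP^k(\chi_n\,\partial P^mf)$, where $\partial\in\{\partial_x,\partial_x\partial_y,\partial_x^2\}$ and $\chi_n\prec\Theta$ is local and stationary.

In the first two cases $\mathbb E\chi_n=0$ by reflection symmetry. In the third, $\mathbb E\chi_n=\nu(\tau)/\nu-1=O(\varepsilon)$. The centred part has the kernel
$$\sum_n\int P^k(z-w)\,(\chi_n-\mathbb E\chi_n)(w)\,\partial P^m(w-z')\,dw .$$
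The squares of the deterministic coefficients add up to $O(N^{-2-\beta/4}e^{-c|z-z'|^2/N})$, also after applying $\sqrt N\nabla_z$. By Hoeffding's inequality and integration over $z'$, this operator has norm $\prec N^{-\beta/8}\Theta$. Hence $\|B_1\|\prec\varepsilon$.

*Step 6: the remaining bounds.* The errors in (4.9) and (4.10) are now $O_\prec(N^C\varepsilon)$ and $O_\prec(N^C\varepsilon^2)$. Step 4, applied to $B_2-\mathbb EB_2$, gives (4.4) with $B=\varepsilon^2$. By (4.9), each $\tilde V_i$ is, up to $O_\prec(N^C\varepsilon)$, a combination of $\prec N^2$ variables $V$ with coefficients $O(1/N)$. Locality gives $\tilde{\mathfrak m}\prec N^{-1}\mathfrak m+N^C\varepsilon$. $\square$

### 4.4. Proof of Theorem 4.1

*Proof of (4.1) at $\tau_*$.* Let $\tau=\tau_*/N$. We expand the parameters at the scales $N\tau$ and $2N\tau$ in terms of the same maps at scale $\tau$, and subtract.

Write $\Psi_n[g]=\Psi_n[0]+Pg+R_n[g]$. Let $g^s_n$ be the sequence with $g^s_{s+1}=0$. By the chain rule,
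$$\frac{\nu(N\tau)}\nu=\frac1{2N}\,\mathbb E\big[\Pi_{2N-1}\cdots\Pi_N\,x^2\big](0),\qquad\Pi_n=P+DR_n[g_n^0].\tag{4.11}$$
Next, $2\Gamma(N\tau)/(\Gamma+\nu T_2)$ is the variance per unit space-time volume of the field
$$\omega_n+R_n[g_n^{s(n)}],\qquad s(n)=N(\lfloor n/N\rfloor-1).\tag{4.12}$$
To see this, iterate the recursion in (4.2). Convolution with $P^k$ does not change an integrated covariance, and $\int q_n=0$. The terms $R_n[g^s_n]$ with $n-s<N$ cancel between consecutive blocks of $N$ steps.

*Trees.* By Proposition 4.7, $R=B_1+B_2+B_3+O_\prec(N^C\varepsilon^3)$ along these sequences. Give order one to $B_1$ and $B_2$, and order two to $B_3$. Up to $O_\prec(N^C\varepsilon^3)$, (4.11) is a sum of expectations of trees, and the variance of (4.12) is a sum of covariances of pairs of trees. In both cases the total order is at most two.

The internal vertices are operators $B_j$, the leaves are fields $\gamma+\omega$, and the edges are powers of $P$. For (4.11) there are at most three edges, and one vertex also takes the input $x^2$. For (4.12) there are at most four edges, and a tree may be the single vertex $\omega$.

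An averaged tree in (4.11) commutes with translations and reflections and kills constants. It therefore maps $x^2$ to a constant. So we may place its root at the origin.

Localise each vertex near a lattice point by a smooth partition of unity. For a leaf, we localise $\omega$ and $\omega'$ in the identity $\partial_x(\gamma+\omega)=\partial_x\omega+\partial_y\omega'$. Each $B_j$ sees only $x$-increments of its inputs. Hence an edge of parabolic length $r=1+|n-n'|^{1/2}+|z-z'|$ costs $r^{-3}$. The input $x^2$ costs the distance of its vertex from the root. There are $O(r^4)$ lattice points within parabolic distance $r$.

*Graphs.* Each tree is multilinear in its vertices, so we may expand in joint cumulants. A cumulant is a signed sum of expectations involving independent copies, so the preceding bounds still apply. By locality, it is negligible unless its vertices lie within distance $\prec1$ of each other. Merging the vertices of each cumulant into one node produces a connected graph.

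A graph with a bridge contributes zero. Indeed, sum over the spatial positions on the side of the bridge that supplies the input. By stationarity, and by reflection if that side contains $x^2$, this input has zero $x$-derivative. The next vertex kills it.

A graph with one node contributes equally for $N$ and $2N$. The other bridgeless graphs with at most four edges are:

- two nodes joined by several edges;
- two double edges in a row;
- a triangle, possibly with one edge doubled;
- a cycle of length four.

Call *marginal* the triangle for (4.11) and the four-cycle for (4.12). The convolution of $r^{-3}$ with itself is $O(r^{-2})$. So in every other graph, the configurations of diameter at least $r$ have total weight $\prec r^{-1}$.

All these graphs carry a prefactor $\prec\varepsilon^2$. At order two this is immediate. At order one, the only case is the covariance of $\omega$ with $B_2(\text{leaf},\text{leaf})$, with both leaves in one node. If $\omega$ lies in that node, we use $\mathfrak m\prec\varepsilon$. If it lies with $B_2$, we use $\|B_2-\mathbb EB_2\|\prec\varepsilon^2$.

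The number $N$ enters only through lower limits on the times of the vertices. Configurations of diameter at most $N^{1/4}$ do not feel these limits, except for a fraction $O(N^{-1/2})$ of the root times. Hence the non-marginal graphs change by $O_\prec(\varepsilon^2N^{-1/4})$ when $N$ is doubled.

*The marginal graphs.* Every node has degree two. This forces two vertices $B_2$, each alone in its node, and leaves grouped in pairs. Replace $\mathbb EB_2(f,f')$ by $\varepsilon\,\partial_xf\,\partial_xf'$. Replace each pair of leaves by continuous white noises of variances $2a$ and $2(1-a)$.

By Taylor expansion, each error contains an edge of cost $r^{-4}$, which makes it non-marginal: its tail is $\prec r^{-1}$. The same holds for configurations with both vertices $B_2$ at equal times. We are left with the corresponding expressions for the field (2.1) with $(s_1,s_2)=(a,1-a)$, summed over the integer time lag $s\neq0$ between the two vertices.

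The stationary covariance of that field has Fourier transform $A(q)e^{-|s||q|^2}$. Here $A=a\cos^2\phi+(1-a)\sin^2\phi$, and $\phi$ is the angle of $q$. Writing $\langle\cdot\rangle$ for the angular average, the triangle and the four-cycle at lag $s$ equal
$$4\varepsilon^2\!\int(1-2sq_x^2)A\,e^{-2s|q|^2}\frac{dq}{(2\pi)^2}=\frac{\varepsilon^2\langle A\sin^2\phi\rangle}{2\pi s},\qquad 2\varepsilon^2\!\int A^2e^{-2|s||q|^2}\frac{dq}{(2\pi)^2}=\frac{\varepsilon^2\langle A^2\rangle}{4\pi|s|}.$$
The first is summed over $s\ge1$. The second is summed over both signs of $s$, which accounts for the factor $2$ in front of $\Gamma(N\tau)$.

Now impose the lower time limits and average over the root time. By scaling, this multiplies each expression by $\Phi(|s|/N)+O(1/N)$. The function $\Phi$ is compactly supported and Hölder continuous, with $\Phi(0)=1$. Doubling $N$ changes $\sum_{s\ge1}\Phi(s/N)/s$ by $\log2+O(N^{-c})$. Finally,
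$$\langle A\sin^2\phi\rangle=\frac{3-2a}8,\qquad\langle A^2\rangle=\frac{3-4a+4a^2}8 .$$
We obtain (4.1) with an error $O_\prec(\varepsilon^2N^{-c}+\varepsilon^3N^C)$. It remains to fix a small $\eta<\eta_0$. $\square$

*Proof of $\mathbf H(2\tau_*)$.* Let $\mathsf d$ denote the increment from $\tau$ to $2\tau$, divided by $\log2$. Then (4.1) gives
$$\begin{aligned}\mathsf d(\varepsilon^{-2})&=\frac{6+4a-8a^2}{32\pi}+O(\Lambda^{-\kappa}),\\ \mathsf da&=(1-a)\Big[\varepsilon^2\,\frac{(2a-1)(4a-3)}{32\pi}+O(\Lambda^{-1-\kappa})\Big],\\ \mathsf d\log(\varepsilon^2\nu)&=-\varepsilon^2\,\frac{a(1-a)}{4\pi}+O(\Lambda^{-1-\kappa}).\end{aligned}\tag{4.13}$$
On $[0,1]$ we have $2\le6+4a-8a^2\le7$. The sum of $\Lambda^{-1-\kappa}$ over all scales is $O(T^\kappa)$. Summing from the first scales gives the bounds on $\varepsilon$ in (H1), as well as $\nu\ge\frac12$ and $\nu\le2T\varepsilon^{-2}\le\Lambda$. The bound on the ratios follows from (4.1).

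Statement (H3) follows from Lemma 4.6 and $\rho_2\prec\varepsilon$.

For (H2), use (4.5) with $N\asymp\Lambda^{b/10}$ and $N\tau=2\tau_*$. If $\|F\|_*\le2\theta$, then $\|F_n\|_*\prec\theta N^{-1/6}\le\varrho\Lambda^{-c}$. The cut-offs of $F_n$ thus have norm at most $\varrho$, and Proposition 4.7 gives $r_n\prec1+\varepsilon\varrho^2\prec1$. Hence $\tilde{\mathcal E}\prec\Lambda^{b/10}$.

All these conclusions hold once $\Lambda$ exceeds a fixed threshold. Since $\Lambda\ge1/T$, the induction closes for $T\le T_*$. $\square$

## 5. Proof of Theorems 2.2 and 2.3

*Proof of Theorem 2.2.* We first compare $D$ with $\nu$. Choose $\tau_*=N\tau$ with $\tau_*\le t<2\tau_*$, and let $M=\lfloor t/\tau\rfloor$. By Lemma 4.5, the particle of $H_{0,\cdot}$ moves by $O_\prec(1)$ during $[M\tau,t]$ and during $[0,\tau]$. By Proposition 4.7, its $x$-displacement over the other $M-1$ steps has second moment $2(M-1)+O_\prec(\varepsilon N^C)$. Hence $D(t)\sim\nu(\tau_*)$.

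Let $V$ be a primitive of $(1-a)(2a-1)(4a-3)$. By (4.13), $V(a)$ increases along the scales up to summable errors, so it converges. The increments of $a$ tend to zero, so its limit points form an interval on which $V$ is constant. Thus $a$ has a limit $a_\infty$. Since $\sum\varepsilon^2=\infty$, we have $a_\infty\in\{\frac12,\frac34,1\}$. Moreover
$$\varepsilon^{-2}\sim\frac{6+4a_\infty-8a_\infty^2}{32\pi}\,\log\tau .\tag{5.1}$$

If $a_\infty<1$, the identity $\nu^{3/2}=T_2\varepsilon^{-2}/(1-a)$ gives (i) or (ii). If $a_\infty=1$, the second line of (4.13) shows that $1-a=O(\Lambda^{-c})$ as $\tau\to\infty$. By the third line, $\varepsilon^2\nu$ then has a finite positive limit. This gives (iii), with $16\pi C_*=\lim\varepsilon^2\nu$.

On the first scales $a=T_1/T+O(T^{3/4})$, and the total error in the recursion for $a$ is $O(T^\kappa)$. The drift points away from $\frac34$ on both sides. Take $c=\kappa/3$. Under either condition of the theorem, $a$ stays on its initial side of $\frac34$, at distance at least of order $T^c$. This identifies $a_\infty$.

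For the value of $C_*$, put $I=\varepsilon^2\nu\,(4a-3)^3/(2a-1)^2$. The main terms of $\mathsf d\log I$ cancel, because
$$-8a+12(2a-1)-4(4a-3)=0 .$$
The errors add up to $O(T^{\kappa-2c})=O(T^c)$. Initially $I=(1+O(T^c))(T_1-3T_2)^3/(T_1-T_2)^2$, and $I\to16\pi C_*$. $\square$

*Proof of Theorem 2.3.* Let $\tau_*$ be a fixed dyadic multiple of $\tau$ exceeding all the times involved. We use steps of scale $\tau/N$, so that these times are integers $n$. We have $H_{0,n}=g_n+H_{n-1,n}$, and Proposition 4.7 gives
$$g_n=\sum_{m=1}^{n-1}P^{n-1-m}(\mathfrak c+\gamma_m+\omega_m)+O_\prec(\varepsilon N^C).$$
Test $\partial_xg_n$ at scale $\tau$. The main term is a sum of $\prec N^2$ local centred variables of size $\prec1/N$. Its cumulants of order at least three tend to zero. Its covariance tends to that of (2.1) with $(s_1,s_2)=(a_\infty,1-a_\infty)$.

The field $H_{n-1,n}$ is a sum of one term $\Psi[0]$ for each scale $\tau'$ between $\tau\Lambda^{-K}$ and $\tau/2N$, and of one flat solution at the smallest of these scales. By locality, the scale $\tau'$ contributes $\prec(\tau'/\tau)^{1/2}$ after testing. The flat solution contributes $\prec\Lambda^{C-K/2}$, by Proposition 4.2 and Lemma 4.3. For $K$ large, the total tends to zero.

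The normalisation in the theorem differs from the units of scale $\tau$ by the factor $\varepsilon\sqrt{\log\tau}$, up to $1+o(1)$. Formula (5.1) gives the stated values of $(s_1,s_2)$. $\square$

## Appendix A

*Proof of Proposition 4.2.* We use the original units. Fix $p\ge\Lambda$, and let $w(z)=(1+|z|)^{4/p}$ and $|\!|\!|F|\!|\!|=\|\sup|F|/w\|_{L^p}$. For stationary $F$, this norm is comparable to $\|\sup_{[0,1]^2}|F|\|_{L^p}$. A maximum over $e^{Cp}$ choices, such as all integer times, costs a constant factor.

*Crude bounds.* Comparing with $\alpha=0$ in (3.2) gives $Q\int\alpha^2\le4Q\int(\partial_xL)^2$ for flat data. The field $\partial_xL$ is smooth and Gaussian, with bounded variance. Hence $|\mathring H_{s,t}|$ and $Q\sup|Z-z|^2$ are at most $(\Xi(1+t-s))^Cw(z)$, where $\|\Xi\|_{L^q}\le q^C$ for all $q\ge p$.

We may discard the event $\{\Xi>e^p\}$, whose probability is at most $\exp(-e^{cp})$. Outside it, $Q[w(Z)^2]\le Cw(z)^2$.

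Let $s\le s'$ and $t-s'=r^2\ge1$. A Fourier computation shows that the $x$-increments of $G_{s,t}-G_{s',t}$ have variance at most $C|x-x'|/r$. After enlarging $\Xi$, they are bounded by
$$\Xi\,w^{1/3}\,(1+|x-x'|/r)^{2/3}.\tag{A.1}$$

We define three finite numbers. Let $\mathfrak h=|\!|\!|\sup_{s,t}|\mathring H_{s,t}||\!|\!|$. Let $\mathfrak o$ be the same norm of $\omega$, maximised over scales up to $8\tau_*$ and integer starting times. Let
$$\mathfrak r=1+\Big|\!\Big|\!\Big|\sup_{s\le t'\le t}\ (1+t-t')^{-1/2}\,Q^{H_{s,\cdot}}\sup_{[t',t]}|X-x|\Big|\!\Big|\!\Big| .$$
Let $N\ge8$ be a power of two bounded by a power of $p$. We claim that
$$\mathfrak h\le p^C(\mathfrak o+\mathfrak r^{2/3}),\qquad \mathfrak r\le p^C(\mathfrak h+\mathfrak r^{2/3}),\qquad \mathfrak o\le p^C(N^C\mathfrak r^{2/3}+N^{-1/2}\mathfrak h).\tag{A.2}$$
Taking $N$ to be a large power of $p$ then gives $\mathfrak h+\mathfrak r\le p^C$.

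*First inequality.* Let $t\ge s+2\tau$. By Lemma 3.1(b), $H_{s,t}-H_{s+\tau,t}$ lies between two averages of $\mathfrak c+\gamma+\omega$, taken at time $s+2\tau$ over the two particles. The difference $G_{s,t}-G_{s+\tau,t}$ is the average of $\gamma$ over a Brownian motion. All three averages have the same $y$-marginal. By (A.1), up to a deterministic constant,
$$|\mathring H_{s,t}-\mathring H_{s+\tau,t}|\le\max Q|\omega(Z)|+\text{error},\qquad |\!|\!|\text{error}|\!|\!|\le p^C\Big(\frac{t-s}\tau\Big)^{1/3}\mathfrak r^{2/3}.\tag{A.3}$$
The constant obeys the same bound, because $\mathring H$ is centred. Choose $\tau$ with $2\tau\le t-s<4\tau$, and repeat $O(p)$ times.

*Second inequality.* Let $I=[t',t'+\tau]$ be a dyadic interval in the grid with origin $s$. Let $\chi_I(z)$ be the mean $x$-displacement over $I$ of the particle of $H_{s,\cdot}$. For $\vartheta\in\{0,\pm\tau^{-1/2}\}$, let $h^\vartheta$ start from $\vartheta x$ at time $s'=\max(s,t'-\tau)$.

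By Lemma 3.1(d), $h^\vartheta$ is the sum of $\vartheta x+\vartheta^2(t-s')+\mathbb EH_{s',t}$, a copy of $\mathring H$, and a sheared version of $G_{s',t}$. The last field differs from $G_{s',t}$ by a stationary Gaussian field of bounded variance.

Apply the lower bound of Lemma 3.1(b) on $I$ to $h^\vartheta-H_{s,\cdot}$. It gives $\vartheta\chi_I\le1+c_I+\text{error}$, where $c_I$ is deterministic and does not depend on $\vartheta$. By (A.1), the error has norm at most $p^C(\mathfrak h+\mathfrak r^{2/3})$. The upper bound of Lemma 3.1(b), with $\vartheta=0$, bounds $c_I$ from above by such an error. Thus $|\chi_I|\le A\sqrt{|I|}\,w$ for all $I$, with $\|A\|_{L^p}\le p^C(\mathfrak h+\mathfrak r^{2/3})$.

We now use a dyadic argument as in [17]. Fix a dyadic interval of length $\tau$. Let $M_j^2$ be the sum of the second moments of the $x$-displacements over its subintervals of length $2^j$. The Markov property and Cauchy–Schwarz give $M_{j+1}\le M_j+CA\sqrt\tau\,w$.

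Formula (3.2) on unit intervals bounds $M_0/\sqrt\tau$, and the oscillation within unit intervals, in the same way as $A$. The expected maximal displacement is bounded by $\sum_jM_j$ plus that oscillation. Every interval is a union of $O(p)$ dyadic intervals and two pieces of length at most one.

*Third inequality.* At scales below $N$ the crude bounds suffice. At scale $N\tau$, the field $\tilde\omega$ is the sum of $N$ terms (A.3), with $s=m\tau$, $0\le m<N$, and $t=2N\tau$. In each term the particle runs for a time of order $N\tau$.

Divide the $y$-axis into intervals $I_j$ of length $p\sqrt\tau$. Then $Q(Y\in I_j)\le CpN^{-1/2}$, and
$$|\omega_m(X,Y)|\le V_{m,j}+\frac{|X|}{\sqrt{\mathfrak r\tau}}\quad\text{for }Y\in I_j,\qquad V_{m,j}=\sup_{x\in\mathbb R,\,y\in I_j}\Big(|\omega_m(x,y)|-\frac{|x|}{\sqrt{\mathfrak r\tau}}\Big).$$
The terms containing $|X|$ contribute at most $CN^{3/2}\sqrt{\mathfrak r}$. By (H1) and (H2), the supremum of $\omega$ on a square of side $\sqrt\tau$ has $L^2$ norm at most $\Lambda^3$. Hence $\mathbb EV_{m,j}\le p^C\sqrt{\mathfrak r}$. Also $\|V_{m,j}\|_{L^p}\le C(1+\mathfrak h)$.

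We may replace $\omega_m$ on $I_j$ by its conditional expectation given the noise over $I_{j-1}\cup I_j\cup I_{j+1}$. By the proof of Lemma 4.3 and the crude bounds, the error is $e^{-cp^2}(1+|x|)$. The $V_{m,j}$ then split into boundedly many independent families.

For independent $V_i\ge0$, Rosenthal's inequality [15] states that
$$\Big\|\sum V_i\Big\|_{L^p}\le Cp\Big(\sum\mathbb EV_i+\Big(\sum\mathbb EV_i^p\Big)^{1/p}\Big).$$
We apply it to $\sum_{m,j}Q(Y\in I_j)V_{m,j}$, whose weights are deterministic. This completes (A.2).

*Conclusion.* Apply Markov's inequality near each lattice point $z$, with $p=\Lambda+C\ell(z)$. This bounds $\mathring H$ and the expected displacement by $(\Lambda\ell(z))^C$, for all starting points and times. The strong Markov property gives the tail bound for flat data.

For tame $g$, Lemma 3.1(b) bounds the relative entropy with respect to the unperturbed particle by $(\Lambda\ell)^C(1+Q|X-x|^{3/4})^{8/9}$. The entropy inequality, applied to a small multiple of $\sup|X-x|^{3/4}$, then gives $Q\sup|X-x|^{3/4}\le(\Lambda\ell)^C$. The strong Markov property again gives the tail. $\square$

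**Lemma A.1.** *There is $\eta_0>0$ such that, for $T$ small and $\tau\le\Lambda^{\eta_0}$, the following hold without any induction hypothesis.*

*(a) $\mathcal E\prec\tau^C$, and the bounds of Proposition 4.7 hold with an extra factor $\tau^C$.*

*(b) $|\nu-1|+|\Gamma-T_1|/T\prec T\tau^C$.*

*(c) For admissible $g$, the particles of $\Psi[g]$ move by $O_\prec(1)$. Their laws are within $O_\prec(\Lambda^{-c})$ of Brownian motion in total variation.*

*In particular $\mathbf H(\tau)$ and the first claim of Theorem 4.1 hold.*

*Proof.* Here $\Lambda\sim1/T$. We use the units with $\nu=1$ and $\varepsilon=\sqrt T$. The crude bounds above already imply Proposition 4.2 at these scales. So we may cut off the noise and the data outside a ball of radius $\Lambda^C$. Then $\|\partial_xL\|_\infty\prec\sqrt\tau$.

Solve (3.1) by Picard iteration in the norm $\sup_t(t-s)^{(1-\beta)/2}\|\partial_xh(t)\|_\infty$. The square of the singularity is integrable in time. Also $\varepsilon\theta^2\tau^C\le\Lambda^{-1/4}$ for small $\eta_0$. The iteration therefore converges to a power series, whose term of order $\varepsilon^j$ is $(j+1)$-linear in the noise and the datum. This gives (a).

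At order zero, $\nu=1$ and $\Gamma=T_1$. The first order corrections are odd in the Gaussian noise, so they vanish. This gives (b).

For $g=0$ the particle has drift $\prec\varepsilon\tau^C$, and (c) follows from Girsanov's theorem. For admissible $g$, Lemma 3.1(b) and the entropy inequality bound the additional relative entropy by $O_\prec(\varepsilon\varrho)$, from any starting point. Pinsker's inequality and the strong Markov property complete (c). $\square$
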